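\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}
\def\bE{\mathbb E}\def\bN{\mathbb N}\def\bP{\mathbb P}\def\bT{\mathbb T}\def\bZ{\mathbb Z}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\fa{\mathfrak a}\def\fm{\mathfrak m}
\def\rH{\mathrm H}\def\rI{\mathrm I}\def\KL{\mathrm{KL}}

\begin{document}
\title{Behrend--Waring--Goldbach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Suppose that the $d$th powers of a set of primes up to $X$ contain no nontrivial solution to a translation-invariant linear equation in $s\ge\max\{d^2+1,25\}$ variables. We show that the set has relative density $O(\exp(-(\log X)^\theta))$, with a positive exponent $\theta=1/2-O(s^{-1/2})$. By Behrend's construction, no exponent beyond $1/2$ is possible in general.
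\end{abstract}
\maketitle

\section{Introduction}

Roth \cite{Rot} proved that a subset of $[N]=\{1,\ldots,N\}$ without three-term progressions has density $o(1)$, and Behrend \cite{Beh} had constructed such sets of density $\exp(-O(\sqrt{\log N}))$. Upper bounds of the shape $\exp(-(\log N)^{\theta-o(1)})$ are now known. Following Kelley and Meka \cite{KM} and Bloom and Sisask \cite{BS}, Raghavan \cite{Rag2} reached $\theta=1/6$ for progressions. For invariant equations in four or more variables, Schoen and Sisask \cite{SS} obtained $\theta=1/5$.

Green \cite{Gre} transferred Roth's theorem to the primes. His method was adapted to the squares by Browning and Prendiville \cite{BP}, and to the $d$th powers of primes by Chow \cite{Cho}. The transfer is expensive, and the resulting savings are iterated logarithms. Savings of this kind also appear in recent work on translation-invariant quadratic forms in dense sets of primes \cite{PTZZ}. In this article we show that, for long equations in powers of primes, Behrend's exponent is nearly the truth.

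Fix an integer $d\ge2$ and nonzero integers $c_1,\ldots,c_s$ with sum zero. Let $K$ be a finite union of proper subspaces of the rational hyperplane
\begin{equation}\label{linear}
c_1x_1+\cdots+c_sx_s=0,
\end{equation}
all containing $(1,\ldots,1)$. We call a solution to
\begin{equation}\label{actual}
c_1x_1^d+\cdots+c_sx_s^d=0
\end{equation}
\emph{trivial} if $(x_1^d,\ldots,x_s^d)\in K$. Let $A$ be a set of primes up to $X$ in which \eqref{actual} has only trivial solutions. Chow \cite[Theorem 1.1]{Cho} showed that if $s\ge d^2+1$ then
\[
|A|\ll\frac X{\log X}(\log\log\log\log X)^{\frac{2-s}d+\eps},
\]
with slightly fewer variables sufficing when $d=3,4$.

\begin{thm}\label{thm1}
Let $r\ge3$ be an integer, and assume $s\ge\max\{d^2+1,\,3r(r-1)+7\}$. Then, for any $\eps>0$,
\begin{equation}\label{bound}
|A|\ll_{\mathbf c,K,d,\eps}\frac X{\log X}\exp\bigl(-(\log X)^{\frac12-\frac1r-\eps}\bigr).
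\end{equation}
\end{thm}

Up to $\eps$, the exponent is $1/6$ for $s\ge25$, $1/4$ for $s\ge43$, and $1/3$ for $s\ge97$. For $d\ge5$ the theorem covers the whole range $s\ge d^2+1$, with exponent $1/2-O(1/d)$.

To see that $1/2$ is the limit, let $S\subseteq[X^d]$ be a set whose solutions to \eqref{linear} all lie in $K$. Averaging over integers $|h|\le X^d$, we find an $h$ such that
\begin{equation}\label{shift}
\#\{p\le X:p^d+h\in S\}\gg\frac X{\log X}\cdot\frac{|S|}{X^d}.
\end{equation}
These primes contain only trivial solutions to \eqref{actual}. If $c_1,\ldots,c_{s-1}>0$ and $K$ is the diagonal, then Behrend's spheres provide such an $S$ of density $\exp(-O(\sqrt{\log X}))$. Hence \eqref{bound} fails, for these equations, with any exponent above $1/2$, however large $s$ is.

Taking $d=2$ in \eqref{shift} also turns Theorem \ref{thm1} into a statement about the integers. For $r\ge4$ it improves on the exponent in \cite{SS}.

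\begin{cor}\label{cor}
Let $r\ge3$ and $s\ge3r(r-1)+7$. If all solutions to \eqref{linear} in $S\subseteq[N]$ lie in $K$, then $|S|\ll N\exp(-(\log N)^{1/2-1/r-\eps})$.
\end{cor}

One would like to have \eqref{bound} with $\exp(-c\sqrt{\log X})$ in place of the exponential, throughout Chow's range. We do not achieve this. By \eqref{shift}, it would show Behrend's bound to be sharp for a linear equation. Nor do we treat the cases $d\le4$, $s\le24$ of his theorem.

As in \cite{Cho}, the quadratic dependence on $d$ comes from a single mean value, and we prove the following more flexible statement.

\begin{thm}\label{main}
Let $t\ge d$ be an integer for which
\begin{equation}\label{hyp}
x_1^d+\cdots+x_t^d=x_{t+1}^d+\cdots+x_{2t}^d
\end{equation}
has at most $X^{2t-d+o(1)}$ solutions in $[X]^{2t}$. Let $r\ge3$ be an integer, and assume $s>2t$, $s\ge4d+3$ and $s\ge3r(r-1)+7$. Then \eqref{bound} holds.
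\end{thm}

Theorem \ref{thm1} follows. For $d\le4$, Hua's lemma \cite[Lemma 2.5]{Vau} permits $t=2^{d-1}$. For $d\ge5$, the value $t=\lfloor d^2/2\rfloor$ is admissible by the work of Bourgain, Demeter and Guth \cite{BDG}; see \cite[\S1]{Cho}.

We do not construct a dense model. The proof has the following ingredients.
\begin{enumerate}
\item An inverse theorem for random walks. If an $n$-step walk visits a point with probability $e^{-T}$, then a single step lands, with probability $\exp(-O(n^{\eps-1}T+1))$, in a translate of a set generated by about $T^{1+\eps}$ elements.
\item Cheap increments. We deduce that a suitable large moment of an autocorrelation yields a gain of $e^E$ on a Bohr set whose rank is little more than $E$.
\item An adaptive $W$-trick. We choose a residue class and a Bohr set together, so that $A$ has no cheap increment and the Bohr set resolves few rational frequencies.
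\item A restriction estimate on this Bohr set, whose constant is independent of the density of $A$.
\end{enumerate}

Several ideas are borrowed. The minimisation and fibring in \S\ref{doubling} come from Gowers, Green, Manners and Tao \cite{GGMT}. Lemma \ref{halving} is a relative of Raghavan's bound in the Freiman--Ruzsa theorem \cite{Rag1}; we prove it from scratch because we need to allow approximate relations. Lemma \ref{sample} is a random sampling argument in the style of Bateman and Katz \cite{BK}. In \S\ref{bohr} we use the sifting of Kelley and Meka \cite{KM}, and correlation rounding as in \cite{RT} takes over the role of Croot--Sisask almost-periodicity \cite{CS}. Rational frequencies in a large spectrum were studied in \cite{BM,GS}. The main new step is the amplification in \S\ref{amplify}, which converts a small power saving in $n$ into the saving $n^{1-\eps}$.

The inverse theorem occupies \S\S\ref{doubling}--\ref{amplify}, and is applied to Bohr sets in \S\ref{bohr}. We carry out the $W$-trick in \S\ref{Wtrick} and study the majorant in \S\ref{sums}. The restriction estimate is proved in \S\ref{restriction}, and Theorem \ref{main} in \S\ref{density}.

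Write $\bT=\mathbb R/\bZ$ and $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to $\bZ$. For $f$ on $\bZ$ put $\hat f(\gamma)=\sum_nf(n)e(\gamma n)$ and $\langle f,g\rangle=\sum_nf(n)g(n)$. The $m$-fold sumset of $B$ is $mB$, its dilate by $m$ is $m\cdot B$, and $u_B$ is the uniform probability measure on $B$. We write $\rH$, $\rI$ and $\KL$ for Shannon entropy, mutual information and relative entropy, with natural logarithms. From \S\ref{bohr} onwards, $X$ is large and $L=\lceil3d\log X\rceil$.

\section{Small doubling}\label{doubling}

In this section and the next, $G$ is a finite abelian group and $L\ge\max\{2,\log|G|\}$ is an integer. We fix $0<\eps\le1/2$. Implied constants do not depend on $G$ or $L$. A \emph{tolerance} is a symmetric subset $R$ of $G$ containing $0$. For a probability measure $\sigma$ on $G$, put
\[
\psi(\sigma;R)=-\log\max_{x\in G}\sigma(x+R),
\]
and note that $\psi(\sigma;R)\le\psi(\sigma*\sigma';R)\le L$. Our goal is the following.

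\begin{thm}\label{LO}
Let $n\ge2$ and $T\ge1$, and suppose $\psi(\sigma^{*n};R)\le T$. Then there exist $\Lambda\subseteq G$ and $M\le L^{O(\log n)}$ such that $|\Lambda|\ll T^{1+\eps}\log n$ and
\[
\psi(\sigma;M(R\cup\pm\Lambda))\ll n^{\eps-1}T+1.
\]
\end{thm}

Given $T$ and an integer $\ell\ge0$, an \emph{$\ell$-extension} of $R$ is a tolerance contained in $L^\ell(R\cup\pm\Lambda)$ for some $\Lambda$ with $|\Lambda|\le\ell T^{1+\eps}$. An $\ell'$-extension of an $\ell$-extension is an $(\ell+\ell')$-extension.

For random variables in $G$, write $V\sim_mW$ if $V-W\in mR$ almost surely. Let $\rH_m(V)$ be the least entropy of a function $q(V)$ with $q(V)\sim_mV$. We shall use the Kaimanovich--Vershik inequality: if $V,Y,Y'$ are independent then
\begin{equation}\label{KV}
\rH(V+Y+Y')-\rH(Y+Y')\le\rH(V+Y)-\rH(Y).
\end{equation}

\begin{lemma}\label{quantise}
Let $V$ have law $\pi$, and suppose $V\sim_m\phi(W)$ for some function $\phi$. Then $\psi(\pi;mR)\le\rI(V;W)$ and $\rH_{4m}(V)\le\rI(V;W)$.
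\end{lemma}

\begin{proof}
Given $W$, the variable $V$ lies in $\phi(W)+mR$. Hence
\[
\rI(V;W)\ge-\bE\log\pi(\phi(W)+mR)\ge-\bE\log\pi(V+2mR),
\]
and the first claim follows. Run through the sets $x+2mR$ in order of decreasing mass, keeping each one that is disjoint from those already kept. Every $x+2mR$ meets a kept set $q(x)+2mR$ of at least the same mass. The kept masses sum to at most $1$, so Gibbs' inequality gives $\rH(q(V))\le-\bE\log\pi(q(V)+2mR)\le\rI(V;W)$.
\end{proof}

\begin{lemma}\label{sample}
If $\psi(\sigma^{*k};R)\le k/4$ then, for some $\Lambda$ with $|\Lambda|\le k$, a translate of $2R+k(\{0\}\cup\pm\Lambda)$ has $\sigma$-mass at least $1/2$.
\end{lemma}

\begin{proof}
Suppose not. Take independent samples $Y_i,Y_i'$ $(i\le k)$ from $\sigma$. Call $i$ \emph{fresh} if $Y_i-Y_i'$ lies outside $2R+k(\{0\}\cup\pm\{Y_j-Y_j':j<i\})$. Given the earlier samples, this has probability at least $1/2$. Now pick one term of each pair by a fair coin, and add the chosen terms. If two different choices give sums in $x+R$, then the last index at which they differ is not fresh. Thus the coins at the other indices determine those at the fresh ones, and
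\[
\sigma^{*k}(x+R)\le\bE\,2^{-\#\{\text{fresh }i\}}\le(3/4)^k<e^{-k/4}
\]
for all $x$, a contradiction.
\end{proof}

\begin{lemma}[Halving]\label{halving}
There is an integer $C=C(\eps)\ge2$ with the following property. If $T\ge1$ and $\psi(\sigma^{*C};R)\le T$, then $\psi(\sigma;R')\le T/2+C$ for some $O(1)$-extension $R'$ of $R$.
\end{lemma}

\begin{proof}
Define $\eta\in(0,1/2)$ by $1+\eta=2^{\eps/(1+\eps)}$. Put $J=\lceil88/\eta\rceil$, $C=4^J$ and $\kappa=T/J$. We may assume that $2C\le T\le L$, so that $\kappa\ge1$.

\emph{Finding small doubling.} Condition independent samples $Y_1,\ldots,Y_C$ from $\sigma$ on their sum lying in the most likely translate of $R$. The resulting law is exchangeable, and has relative entropy at most $T$ with respect to $\sigma^{\otimes C}$. By superadditivity, any $2^J$ of the variables have relative entropy at most $\kappa$. Put $S_j=Y_1+\cdots+Y_{2^j}$ and $m_j=(3600L)^{J-j+1}$ for $0\le j\le J$. Lemma \ref{quantise}, applied to $S_j$ and the sum of the remaining variables, gives $\rH_{m_j}(S_j)\le T$. Hence there is $j<J$ with
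\[
\rH_{m_{j+1}}(S_{j+1})\le u+\kappa,\qquad\text{where }u=\rH_{m_j}(S_j)\le T.
\]
Write $m=m_{j+1}$, $V=S_j$, $W=S_{j+1}-S_j$ and $\pi=\sigma^{*2^j}$. Then $\rI(V;W)\le\kappa$ and $\KL(V\|\pi)\le\kappa$. Choose $Q\sim_mV+W$ with $\rH(Q)\le u+\kappa$. Lemma \ref{quantise} gives $u\le\rI(W;V,Q)\le\kappa+\rH(Q\mid V)$, whence $\rI(V;Q)\le2\kappa$.

As in the entropic Balog--Szemer\'edi--Gowers lemma, let $(V_1,W_1)$ and $(V_2,W_2)$ be copies of $(V,W)$ that are conditionally independent given $Q$. Computing the total correlation of these four variables in two ways yields
\[
\rI(V_1,W_2;V_2,W_1)\le2\rI(V;W)+\rH(Q)\le u+3\kappa.
\]
Since $V_1-W_2\sim_{2m}V_2-W_1$, Lemma \ref{quantise} supplies $Q'\sim_{8m}V_1-W_2$ with $\rH(Q')\le u+3\kappa$. Note that $V_1+V_2\sim_{9m}Q+Q'$.

For any $a\in\bN$ there is $i\in[100L]$ with $|(i+1)aR|\le e^{1/100}|iaR|$. We call a uniform variable $Z$ on $iaR$ an \emph{$a$-noise}. It satisfies $\rH(Z+E)\le\rH(Z)+1/100$ for every variable $E$ with values in $aR$, whether or not $E$ is independent of $Z$. Let $Z$ be an independent $9m$-noise. It lies in $m'R$, where $m'=900Lm=m_j/4$. Put $\cE(Y)=\rH(Y+Z)-\rH(Z)$, and let $V^q$ denote $V$ conditioned on $Q=q$. Averaging over $q$,
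\[
\bE_q\,\cE(V_1^q+V_2^q)\le u+4\kappa,\qquad\bE_q\,\cE(V^q)\ge u-2\kappa,\qquad\bE_q\,\KL(V^q\|\pi)\le3\kappa.
\]
The middle inequality holds because $u\le\rI(V;V+Z)\le\rI(V;Q)+\rI(V;V+Z\mid Q)$.

\emph{Minimisation.} Choose independent $\xi_1,\xi_2$, supported in the support of $\pi$, to minimise
\[
(1+J^{-1})\cE(\xi_1+\xi_2)-\tfrac12\bigl(\cE(\xi_1)+\cE(\xi_2)\bigr)+\tfrac\eta2\bigl(\KL(\xi_1\|\pi)+\KL(\xi_2\|\pi)\bigr).
\]
The minimum is at most $11\kappa$, by the preceding averages. Put $\xi=\xi_1+\xi_2$. As $\cE(\xi)\ge\cE(\xi_i)$, we obtain
\begin{equation}\label{minimiser}
\cE(\xi)\le11T,\qquad\KL(\xi_1\|\pi)\le22\kappa/\eta\le T/4.
\end{equation}

For $Y$ independent of $\xi$, put $\delta(Y)=\rH(\xi+Y)-\rH(Y)$. Let $Z'$ be an $m'$-noise, and suppose that $Y$ has a copy of $Z'$ as an independent summand. With $Y',\xi_1',\xi_2'$ denoting independent copies, put
\[
O_1=\xi_1+\xi_2'+Y,\qquad O_2=\xi_2+\xi_1'+Y',\qquad Y^+=Y+Y'+\xi_1'+\xi_2'.
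\]
Condition each $\xi_i$ on $O_i$. On average, this raises $\KL(\xi_i\|\pi)$ by $\rI(\xi_i;O_i)$, lowers $\cE(\xi_i)$ by at most the same amount, and lowers $\cE(\xi)$ by
\[
\rI(\xi+Z;O_1,O_2)\ge\rH(\xi+Y^+)-\rH(Y^+-Z)\ge\delta(Y^+)-1/100.
\]
Here we used \eqref{KV}, which also gives
\[
\rI(\xi_1;O_1)+\rI(\xi_2;O_2)\le\bigl(\rH(\xi+Y)-\rH(\xi_2+Y)\bigr)+\bigl(\rH(\xi_2+Y)-\rH(Y)\bigr)=\delta(Y).
\]
Minimality therefore implies that
\begin{equation}\label{fibring}
\delta(Y^+)\le\tfrac12(1+\eta)\delta(Y)+1/100.
\end{equation}

\emph{Slow growth.} By \eqref{KV} and \eqref{minimiser}, we have $\delta(Z')\le\cE(\xi)+1/100\le12T$. Iterating \eqref{fibring}, we see that $\delta(Y)\le12T((1+\eta)/2)^i+1/25$ when $Y$ is a sum of $2^i-1$ copies of $\xi$ and $2^i$ copies of $Z'$. Let $\Sigma$ be a sum of $k=2^\ell-1$ copies of $\xi$, and let $Z^*$ be a sum of $2^\ell$ copies of $Z'$, all independent. Adding the copies of $\xi$ one at a time and using \eqref{KV},
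\[
\rI(\Sigma;\Sigma+Z^*)\le12T(1+\eta)^\ell/\eta+k/25.
\]
This is at most $k/4$ for some $k\ll T^{1+\eps}$. By Lemma \ref{quantise}, the law of $\Sigma$ has mass at least $e^{-k/4}$ on a translate of $L^{O(1)}R$, and then so does the law of a sum of $k$ copies of $\xi_1$. By Lemma \ref{sample}, the variable $\xi_1$ lies with probability at least $1/2$ in a translate of an $O(1)$-extension $R'$. Finally,
\[
\psi(\sigma;R')\le\psi(\pi;R')\le2\KL(\xi_1\|\pi)+2\log2\le T/2+C.\qedhere
\]
\end{proof}

Iterating the lemma $k$ times, we find that
\begin{equation}\label{iterated}
\psi(\sigma^{*C^k};R)\le T\quad\Longrightarrow\quad\psi(\sigma;R')\le2^{-k}T+2C
\end{equation}
for some $O_k(1)$-extension $R'$.

\section{Amplification}\label{amplify}

The saving in \eqref{iterated} is a small power of the number of steps. To improve it, we use the fact that a sum of $2^b-1$ indicator functions has only $b$ binary digits. With $C$ as in Lemma \ref{halving}, fix $b\ge2$ so large that $k=\lceil\sqrt b\,\rceil$ and $n_0=2^b-1$ satisfy
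\begin{equation}\label{bchoice}
2^{1-k}+C^k/n_0\le1/(2b).
\end{equation}

We first isolate the combinatorics. Let $h$ be an increasing submodular function of finite families $\cF$ of finite subsets of $\bN$, vanishing on the empty family and invariant under permutations of $\bN$. Write $h(\cF'\mid\cF)=h(\cF\cup\cF')-h(\cF)$, and let $h_M$ be the value of $h$ on the single set $[M]$. We call $h$ a \emph{system} if the following hold.
\begin{enumerate}
\item[(i)] If $1_I$ is an integer combination of indicators of members of $\cF$, then $h(I\mid\cF)=0$.
\item[(ii)] We have $h(\{1\},\ldots,\{M\})=Mh_1>0$ for all $M$.
\item[(iii)] If $\sum_{i=1}^{n_0}1_{I_i}=\sum_{j=0}^{b-1}2^j1_{I_j'}$ then, for all $\cF$,
\[
\frac{2b}{n_0}\sum_ih(I_i\mid\cF)\le\sum_jh(I_j'\mid\cF)+\sum_ih(I_i\mid\cF)-h(I_1,\ldots,I_{n_0}\mid\cF).
\]
\end{enumerate}
A system \emph{has exponent} $\theta$ if $h_M\le M^\theta h_1$ whenever $M$ is a power of two.

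\begin{lemma}\label{system}
No system has exponent $\theta<1$.
\end{lemma}

\begin{proof}
By (i), (ii) and submodularity, $h$ is additive over families supported on disjoint subsets of $\bN$. Moreover $h_2\ge h(\{1,2\}\mid\{2\})=h_1$, so no exponent is negative. It thus suffices to pass from a system of exponent $\theta<1$ to one of exponent $\theta-c$, where $c=1/(2n_0^2)$.

There are two ways to make new systems. \emph{Blocking} replaces the points of $\bN$ by disjoint blocks of size $w$, and turns $h_M$ into $h_{wM}$. \emph{Pairing} forms the decreasing limit
\[
h'(\cF)=\lim_{M\to\infty}h\bigl(\{2\cdot I:I\in\cF\}\mid\{1,2\},\{3,4\},\ldots,\{2M-1,2M\}\bigr).
\]
Properties (i) and (iii) are inherited in both cases. Additivity gives (ii), with $h_1'=2h_1-h_2$, which is positive as $\theta<1$.

Let $M=2^m$. Identify $[2M]$ with $\{0,1\}^{m+1}$, so that the two members of each pair differ in the last coordinate only. Put $I_i=\{v:v_i=1\}$ and $a_i=h(I_i\mid I_1,\ldots,I_{i-1})$. By symmetry the $a_i$ decrease. We have $a_1=h_M$ and, since $I_1,\ldots,I_m$ are unions of pairs, $a_{m+1}\ge h_M'$.

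Suppose $i+n_0\le m+1$, and let $I_j'$ be the set of $v$ for which the $j$th binary digit of $v_i+\cdots+v_{i+n_0-1}$ is $1$. Complementing these $n_0$ coordinates complements all $b$ digits. Thus $I_j'$ contains half of every atom generated by $I_1,\ldots,I_{i-1}$, and so $h(I_j'\mid I_1,\ldots,I_{i-1})=a_i$ by symmetry. Applying (iii) to $I_i,\ldots,I_{i+n_0-1}$ gives
\[
2ba_i\le ba_i+n_0a_i-n_0a_{i+n_0}.
\]
Hence $a_{i+n_0}\le(1-1/n_0)a_i$, and therefore $h_M'\le2M^{-2c}h_M$. It follows that $h_M'/M^{\theta-c}\to0$ along the powers of two, so this ratio is maximal at some power of two $w$. Blocking $h'$ by $w$ produces a system of exponent $\theta-c$.
\end{proof}

\begin{lemma}\label{onestep}
There is an integer $J=J(\eps)\ge2$ with the following property. If $T\ge J^2$ and $\psi(\sigma^{*J};R_0)\le T$, then $\psi(\sigma;R')\le J^{\eps-1}T$ for some $(J+1)$-extension $R'$ of $R_0$.
\end{lemma}

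\begin{proof}
Suppose that there is a counterexample for every $J$. We shall construct a system of exponent $1-\eps/2$ by letting $J\to\infty$. Implied constants below are independent of $J$.

Put $\kappa=T/J$, so that $J\le\kappa$ and $\log T\ll\kappa$. Choose $0\le J'\le J$, $\ell\ge0$ and an $\ell$-extension $R$ of $R_0$ to minimise $\psi(\sigma^{*J'};R)+\kappa(\ell-2J')$. The minimum is at most $-T$. Therefore $J'\ge J/2$, $\ell\le J$ and $\psi_0:=\psi(\sigma^{*J'};R)\le T$. By minimality, if $0\le m\le J'$ and $R'$ is an $\ell'$-extension of $R$ then
\begin{equation}\label{stable}
\sigma^{*(J'-m)}(y+R')\le\exp(-\psi_0+\kappa(2m+\ell'))\qquad(y\in G).
\end{equation}

Fix $x$ with $\sigma^{*J'}(x+R)=e^{-\psi_0}$, and put
\[
B_m=\{y:\sigma^{*(J'-m)}(x-y+R)\ge2^{-J-1}e^{-\psi_0}\}.
\]
Let $\cN_m\subseteq B_m$ be maximal such that the sets $y+R$ $(y\in\cN_m)$ are disjoint. Then $|\cN_m|\le e^{2T}$. For $m\ge1$, applying \eqref{stable} to $R'+R$ shows that
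\begin{equation}\label{scattered}
|\cN_m\cap(y+R')|\le e^{O(m\kappa)}\quad\text{for every $O(1)$-extension $R'$ of $R$ and $y\in G$.}
\end{equation}

Take independent samples $Y_1,\ldots,Y_{J'}$ from $\sigma$, and write $S_I=\sum_{v\in I}Y_v$. The event that $S_{[J']}\in x+R$ and $S_I\in B_{|I|}$ for all $I$ has probability at least $e^{-\psi_0}/2$, by a union bound. We condition on it. The law remains exchangeable and, by \eqref{stable}, any $m$ of the variables have density at most $2e^{2m\kappa}$ with respect to $\sigma^{\otimes m}$. Let $Q_I\in\cN_{|I|}$ be obtained from $S_I$ by a rule depending only on $|I|$, with $Q_I\sim_2S_I$. Put $H_m=\rH(Q_{[m]})\le2T$.

As we have a counterexample, $H_1\ge\psi(\sigma;2R)-2\kappa-1\ge J^\eps\kappa/2$ for large $J$. Let $w$ maximise $H_w/w^{1-\eps/2}$ among the powers of two up to $J/2$. Then $H_w\ge w^{1-\eps/2}J^\eps\kappa/2$, which implies that
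\[
w\kappa=o(H_w),\qquad w=o(J).
\]
Group the indices into blocks of size $w$, and from now on let $I$ refer to a set of blocks. Put $h^{(J)}(\cF)=\rH((Q_I)_{I\in\cF})/H_w$. We claim that each fixed instance of (i), (ii) and (iii) holds with error $O(w\kappa/H_w)=o(1)$. Granting this, $h^{(J)}(\cF)$ is bounded for each $\cF$, and a pointwise subsequential limit is a system. By the choice of $w$ it has exponent $1-\eps/2$, contradicting Lemma \ref{system}.

Property (i) follows from \eqref{scattered}, and (ii) from the density bound. For (iii), fix the value of $(Q_I)_{I\in\cF}$ and work with the conditional law; we average over this value at the end. Abbreviate $Q_{I_i}$ to $Q_i$ and $Q_{I_j'}$ to $Q_j'$. Let $\pi_i$ be the law of $Q_i$, and define its \emph{level} to be
\[
l_i=\min\{\lfloor-\log\pi_i(Q_i)\rfloor,\lceil3T\rceil\}.
\]
Since $Q_i$ takes at most $e^{2T}$ values, $\bE l_i\ge\rH(Q_i)-O(1)$. Let $W$ be the list of all the $Q_j'$ and $l_i$. Let $T_W$ be the relative entropy of $(Q_i)_i$ given $W$, with respect to $\bigotimes_i\pi_i$. Then
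\[
\bE T_W\le\sum_j\rH(Q_j')+\sum_i\rH(Q_i)-\rH(Q_1,\ldots,Q_{n_0})+O(\log T).
\]
It therefore suffices to prove, for each value of $W$, that
\begin{equation}\label{levels}
n_0^{-1}\sum_il_i\le T_W/(2b)+O(w\kappa).
\end{equation}

This is trivial unless $T_W\le8bT$. Let $\pi_i'$ be the restriction of $\pi_i$ to the points of level $l_i$, each of which has mass at most $e^{-l_i}$. As $\sum_iQ_i\sim_{4n_0}\sum_j2^jQ_j'$, the convolution of the $\pi_i'$ has mass at least $e^{-T_W}$ on some translate of $4n_0R$. The same then holds for any nonempty subfamily of the $\pi_i'$. In particular $l_i\le T_W+O(w\kappa)$ for every $i$, by \eqref{scattered}.

Now let $\pi$ be the average of the $\pi_i'$ over the $C^k$ indices of highest level. Then $\pi^{*C^k}$ has mass $\gg e^{-T_W}$ on a translate of $4n_0R$, so $\pi(G)\gg\exp(-2^{-k}T_W)$. Applying \eqref{iterated} to $\pi/\pi(G)$, we find a translate of an $O(1)$-extension of $R$ with $\pi$-mass $\gg\exp(-2^{1-k}T_W)$. By \eqref{scattered}, the least of these $C^k$ levels is at most $2^{1-k}T_W+O(w\kappa)$. Now \eqref{levels} follows from \eqref{bchoice}.
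\end{proof}

\begin{proof}[Proof of Theorem \ref{LO}]
Let $J^a\le n<J^{a+1}$, so that $\psi(\sigma^{*J^a};R)\le T$. Apply Lemma \ref{onestep} to $\sigma^{*J^{a-1}},\ldots,\sigma^{*J},\sigma$ in turn, replacing the current bound by $J^2$ whenever it is smaller. The final bound is at most $\max\{J^{a(\eps-1)}T,J^2\}$, for an $O(\log n)$-extension of $R$.
\end{proof}

\section{Bohr sets}\label{bohr}

A \emph{gauge} is a symmetric subadditive function $|\cdot|_*:\bZ\to[0,\infty]$ with $|0|_*=0$, whose balls $B(\rho)=\{h:|h|_*\le\rho\}$ are finite. It has \emph{dimension at most $D$} if, for all $\rho>0$, every set of diameter at most $\rho$ is a union of $4^D$ sets of diameter at most $\rho/2$. In this case $|B(2\rho)|\le16^D|B(\rho)|$. For an integer $m\ne0$, a finite set $\Lambda\subset\bT$ and $M\ge1$, the set
\[
B[m,\Lambda,M]=\{h\in m\cdot B(1/M):\|\gamma h\|\le1/M\ (\gamma\in\Lambda)\}
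\]
is the unit ball of a gauge of dimension at most $D+|\Lambda|$, with balls $B[m,\Lambda,M/\rho]$.

All our gauges will have dimension at most $L$. By the pigeonhole principle, for each $\rho>0$ there is then $\rho'\in[\rho/2,\rho]$ such that
\[
P=B(\rho'),\quad P^+=B(\rho'+\rho L^{-2})\qquad\text{satisfy}\qquad|P^+|\le(1+O(1/L))|P|.
\]
We call such a ball $P$ \emph{$\rho$-regular}. Comparing $u_P$ with its translates gives
\begin{equation}\label{period}
|\hat u_P(\gamma)|\,|1-e(\gamma h)|\ll1/L\qquad(\gamma\in\bT,\ h\in B(\rho L^{-2})).
\end{equation}

For $B\subset\bZ$, put $B^\perp=\{\gamma\in\bT:\|\gamma h\|\le1/8\text{ for all }h\in B\}$. Considering the multiples $h,2h,\ldots,kh$ shows that
\begin{equation}\label{multiples}
\|\gamma h\|\le1/(8k)\qquad(\gamma\in B(\rho)^\perp,\ h\in B(\rho/k),\ k\in\bN).
\end{equation}
Let $\chi_\rho$ be the $2L^2$-fold convolution of $u_P$, where $P$ is $\rho/(2L^2)$-regular. This is a symmetric probability measure on $B(\rho)$. By \eqref{period},
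\begin{equation}\label{chi}
\hat\chi_\rho\ge0,\qquad\hat\chi_\rho\le e^{-L^2}\text{ outside }B(\rho L^{-5})^\perp,\qquad\chi_\rho(0)\le|B(\rho L^{-3})|^{-1}.
\end{equation}

Put $\phi^\circ(h)=\sum_n\phi(n)\phi(n+h)$, and let $\phi^{\circ m}$ be the $m$-fold convolution of $\phi^\circ$. A function is \emph{completely positive} if it is a finite sum of functions $\phi^\circ$, with each $\phi\ge0$ finitely supported. This class is closed under convolution. It is also closed under products, since
\begin{equation}\label{sift}
\phi_1^\circ\phi_2^\circ=\sum_a\bigl(\phi_1(\cdot)\phi_2(\cdot+a)\bigr)^\circ.
\end{equation}

A positive definite function $g$ can be written as $g(h)=\int e(\gamma h)\d\sigma_g(\gamma)$, with $\sigma_g\ge0$. For a measure $\sigma$ on $\bT$, put
\[
\fm(\sigma;B)=\sup_{\gamma\in\bT}\sigma(\gamma+B^\perp),\qquad\fm(g;B)=\fm(\sigma_g;B).
\]
If also $g\ge0$, and $\xi$ is a probability measure on $B$ with $\hat\xi\ge0$, then
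\begin{equation}\label{compare}
\fm(g;B)\le2\langle g,\xi\rangle.
\end{equation}
Indeed, $\hat\xi\ge1/2$ on $B^\perp$, and $\int\hat\xi(\gamma'-\gamma)\d\sigma_g(\gamma')=\sum_hg(h)\xi(h)e(-\gamma h)\le\langle g,\xi\rangle$.

\begin{lemma}[Increments]\label{increment}
Fix $0<\eps\le1/2$ and $C\ge1$. Let $B(1)\subseteq[-X^d,X^d]$, and let $U,E\ge1$ with $U^4E\le L$. Let $g$ be completely positive with $g(0)\le1$. Suppose $\fm(g^p;B(1))\ge\theta^p$, where $p\le CU$ is a positive integer and $\theta\ge e^{-CUE}$. Then there exist $\Lambda$ and $M$ with $|\Lambda|\le U^4EL^\eps$ and $\log M\ll\log^2L$ such that
\[
\fm(g;B[1,\Lambda,M])\ge\theta e^{-O(E)}.
\]
\end{lemma}

\begin{proof}
Put $\eps'=\eps/20$ and $\kappa=EL^{-\eps'}$. Let $P_1$ be $\frac12$-regular, and let $P_2$ be $L^{-3}$-regular.

\emph{Sifting.} The sequence $\phi(i)=\log\langle g^i,u_{P_1}^\circ\rangle$ is convex and non-increasing, with $\phi(0)=0$. Put $\phi'_i=\phi(i)-\phi(i-1)$. By \eqref{compare} we have $\phi'_p\ge\phi(p)/p\ge\log\theta-1$. So there is $i$ with $p\le i\ll UL^{\eps'}$ and $\phi'_{i+1}-\phi'_i\le\kappa$. Moreover, $D_1:=1-\phi(i)\ll U^2EL^{\eps'}$.

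Consider the probability measure $\omega=e^{-\phi(i)}g^iu_{P_1}^\circ$. By \eqref{sift} it is the law of $Z_1-Z_2$, where $Z_1,Z_2,\ldots$ take values in $P_1$, and are independent and identically distributed given some variable $\fa$. Jensen's inequality gives $\rH(Z_1\mid\fa)\ge-\log\omega(0)\ge\log|P_1|+\phi(i)$, as well as
\begin{equation}\label{moments}
\bE\log g(Z_1-Z_2)\ge-\log\bE\,g(Z_1-Z_2)^{-1}\ge\phi'_i.
\end{equation}
We also have $\bE\,g(Z_1-Z_2)=e^{\phi'_{i+1}}$.

\emph{Correlation rounding.} Let $Y$ be independent and uniform on $P_2$, and put $O_l=Y+Z_l$. As $O_1\in P_1^+$, we have $\rI(O_1;Y\mid\fa)\le D_1$. With $k=\lceil D_1/\kappa\rceil$, the chain rule gives
\[
\sum_{l=2}^{k+1}\rI(O_1;O_l\mid\fa,O_2,\ldots,O_{l-1})\le D_1.
\]
By symmetry there is a list $\cF$, consisting of $\fa$ and at most $k$ of $O_3,O_4,\ldots$, for which $\rI(O_1;O_2\mid\cF)\le\kappa$. Further, $\rI(Y;\cF)\le kD_1\ll U^4EL^{3\eps'}$.

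Let $\iota$ be the logarithm of the conditional density of $Y$ given $\cF$, with respect to $u_{P_2}$, evaluated at $Y$. Its mean is $\rI(Y;\cF)$, and its negative part has mean at most $1$. Hence $\bP(\iota>T)\le L^{-2\eps'}$ for some $T\asymp U^4EL^{5\eps'}$. Let $\cF'$ be $\cF$ together with the indicator of this event. The indicator has entropy at most $\kappa$, so $\rI(O_1;O_2\mid\cF')\le2\kappa$.

Given $\cF'$, the variables $Y,Z_1,Z_2$ are independent. Let $Y'$ be a further conditionally independent copy of $Y$, and put
\[
F(h)=\bE\bigl(g(Z_1-Z_2+h)\mid\fa\bigr),\qquad F_*=\bE\bigl(F(Y-Y')\mid\cF'\bigr).
\]
The function $F$ is nonnegative and positive definite, with $\sigma_F\le\sigma_g$. In particular $F_*\le F(0)$. The product of the conditional laws of $O_1$ and $O_2$ is the law of $(Y+Z_1,Y'+Z_2)$. The variational formula for relative entropy, applied to $\log g(O_1-O_2)$, therefore combines with \eqref{moments} to give
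\[
\bE\log F_*\ge\phi'_i-2\kappa\ge\phi'_{i+1}-3\kappa.
\]
As $\bE F(0)=e^{\phi'_{i+1}}$, the mean of $\log(F(0)/F_*)$ is at most $3\kappa$, and that of $\max\{0,\phi'_{i+1}-\log F(0)\}$ is at most $3\kappa+1$. By Markov's inequality, we can fix an outcome of $\cF'$ for which
\[
F_*\ge e^{-12\kappa}F(0),\qquad F(0)\ge\theta e^{-12\kappa-5},\qquad\iota\le T,\qquad\bP(\iota\le T\mid\cF)\ge1/2.
\]
The conditional law of $Y$ is now at most $2e^Tu_{P_2}$.

\emph{The random walk.} Put $F_1=F/F(0)$, $\sigma=\sigma_{F_1}$ and $n=\lceil T/\kappa\rceil+1\le L^2$. Jensen's inequality gives
\[
\langle F_1^n,u_{P_2}^\circ\rangle\ge\tfrac14e^{-2T-12\kappa n}\ge e^{-O(T)}.
\]
Since $u_{P_2}\le2u_{P_2^+}*\chi_{L^{-5}}$, it follows from \eqref{chi} that $\sigma^{*n}(R)\ge e^{-O(T)}$, where $R=B(L^{-10})^\perp$.

Round $\sigma$ to the subgroup $G$ of $\bT$ of order $\lceil X^{2d}\rceil$. A sum of at most $n$ rounding errors lies in $R$. We may thus apply Theorem \ref{LO}, with tolerance $2R\cap G$ and with $\eps'/2$ in place of $\eps$. After undoing the rounding, we obtain $|\Lambda|\le U^4EL^\eps$ and $M_0\le L^{O(\log L)}$ such that a translate of $M_0(R\cup\pm\Lambda)$ has $\sigma$-mass at least
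\[
\exp\bigl(-O(n^{\eps'/2}\kappa+1)\bigr)\ge e^{-O(E)}.
\]
By \eqref{multiples}, we have $M_0(R\cup\pm\Lambda)\subseteq B[1,\Lambda,8M_0L^{10}]^\perp$. Since $\sigma_g\ge F(0)\sigma$, the lemma follows.
\end{proof}

\section{The $W$-trick}\label{Wtrick}

We now begin the proof of Theorem \ref{main}. Fix a small $\eps>0$, put $j=r-2$, and define
\begin{equation}\label{parameters}
\Delta=L^{(1-6\eps)(\frac12-\frac1r)},\qquad U=\Delta^{1/j},\qquad\eta=U^{-4}L^{-\eps},\qquad z=\exp(L^{1/2-\eps}).
\end{equation}
Then $\Delta^2U^4=L^{1-6\eps}$ and $U\Delta=o(\log z)$. By a dyadic decomposition, it suffices to reach a contradiction when $X$ is large and
\[
A\subseteq(X/2,X],\qquad|A|\ge Xe^{-\Delta}.
\]

The fundamental lemma of sieve theory \cite[Lemma 6.3]{IK} provides weights $|\lambda_l|\le1$, supported on squarefree $l\le\exp(L^{1-\eps})$ whose prime factors are less than $z$, with the following properties. We have $\lambda_1=1$, the function $\varpi(x)=\sum_{l\mid x}\lambda_l$ is nonnegative, and uniformly in $W$,
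\begin{equation}\label{sieve}
\sum_{(l,W)=1}\frac{\lambda_l}l\le\bigl(1+O(e^{-\sqrt L})\bigr)V_W,\qquad V_W:=\prod_{p<z,\ p\nmid W}(1-1/p)\gg1/L.
\end{equation}

Let $W\le X^{1/4}$ be a multiple of $W_0=\lfloor\log L\rfloor!$, let $b\in[W]$ be coprime to $W$, and put $N=(2X)^d/(dW)$. Our majorant is
\[
\nu(n)=V_W^{-1}x^{d-1}\varpi(x)\quad\text{if }n=\frac{x^d-b^d}{dW},\quad1\le x\le2X,\quad x\equiv b\bmod W,
\]
with $\nu(n)=0$ otherwise. Let $f$ be the restriction of $\nu$ to the points with $x\in A$. We regard $f$ and $\nu$ as measures.

A \emph{frame} consists of such a pair $(W,b)$ with $f\ne0$, an integer $D\ge1$, and a gauge of dimension at most $D$ satisfying $|h|_*\ge16^d|h|/N$. The last condition ensures that $\operatorname{supp}f+B(2)\subseteq[1,N]$. The \emph{density} of the frame is
\[
\delta=\max_{\emptyset\ne E\subseteq\operatorname{supp}f}\frac{f(E)}{\nu(E+B(1))}\le1.
\]
Put $\rho_*=L^{-40}$. Let $v$ be the maximum of $\hat\omega(0)$ over functions $\omega\ge0$ supported on $B(\rho_*)$ with $\omega(0)=1$ and $\hat\omega\ge0$. Then $|B(\rho_*/2)|\le v\le|B(\rho_*)|\le N$. We choose a frame to maximise
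\[
\log\delta-\eta D-\frac\eta{\Delta L^\eps}\Bigl(\log\frac Nv+L^{-2\eps}\log W\Bigr),
\]
which takes only finitely many values above any given level. The choice $W=W_0$, $D=1$, $|h|_*=16^d|h|/N$ gives $\delta\gg e^{-\Delta}/L$ for some $b$, so the maximum is at least $-2\Delta$. The chosen frame, fixed from now on, therefore satisfies
\begin{equation}\label{frame}
\delta\ge e^{-2\Delta},\qquad D\le2\Delta/\eta,\qquad\log(N/v)\le2L^{1-4\eps},\qquad\log W\le2L^{1-2\eps}.
\end{equation}
In particular $D=o(L)$, $W=X^{o(1)}$ and $|B(\rho_*)|=X^{d-o(1)}$.

\begin{lemma}\label{spread}
Fix an integer $m\ne0$. If $\Lambda\subset\bT$ is finite and $L\le M\le\exp(O(\log^2L))$, then
\[
f(E)\le e^{2\eta|\Lambda|+o(1)}\,\delta\,\nu(E+B[m,\Lambda,M])\qquad(E\subseteq\bZ).
\]
\end{lemma}

\begin{proof}
Keep $(W,b)$, and use the gauge with unit ball $B[m,\Lambda,M]$ and dimension at most $D+|\Lambda|$. By the pigeonhole principle, its ball of radius $\rho_*/2$ has at least
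\[
|B(\rho_*/(4M))|\,\lceil2M/\rho_*\rceil^{-|\Lambda|}\ge v\exp\bigl(-O((D+|\Lambda|)\log^2L)\bigr)
\]
elements. By maximality and \eqref{frame}, the new frame has density at most $e^{2\eta|\Lambda|+o(1)}\delta$.
\end{proof}

\begin{lemma}\label{rationals}
Uniformly for $2\le Y\le X^{1/5}$, the set $R_0=B(L^{-36})^\perp$ contains at most $Y^{o(1)}$ rationals of denominator at most $Y$.
\end{lemma}

\begin{proof}
Put $R_*=B(\rho_*)^\perp\supseteq LR_0$. For $q\le X^{1/5}$, consider the frames with modulus $qW$, a class $b'\equiv b\bmod W$, and gauge $h\mapsto|qh|_*$. Any class that meets $A$ is coprime to $qW$. Splitting an extremal set $E$ according to $b'$, we see that one of these frames has density at least $\delta$. For it, $N$ is replaced by $N/q$, and $v$ by at least $\sum_h\omega(qh)=q^{-1}\sum_{a\bmod q}\hat\omega(a/q)$, where $\omega$ is extremal for $v$. Maximality gives $\sum_a\hat\omega(a/q)\le q^c\,\hat\omega(0)$, with $c=L^{-2\eps}$. As $\hat\omega\ge\hat\omega(0)/2$ on $R_*$,
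\begin{equation}\label{onemodulus}
\#\{a\bmod q:a/q\in R_*\}\le2q^c-1\le q^{2c}.
\end{equation}
Next, $|\hat u_{B(\rho_*)}|\ge1/2$ on $R_*$. By the large sieve, $R_*$ contains $O(N/v)$ rationals of denominator at most $X^{1/5}$.

Put $k=\lceil L^\eps\rceil$ and $Y_i=Y^{k^i}$, and let $i_0$ be maximal with $Y_{i_0}\le X^{1/5}$. Then $k^{i_0}\le L$, so $i_0\le1/\eps$. For $i\le i_0$, let $Y_i^{\theta_i}$ be the number of rationals in $k^iR_0\subseteq R_*$ of denominator at most $Y_i$. The large sieve bound and \eqref{frame} give $\theta_{i_0}\ll L^{-3\eps}$.

Let $i<i_0$. Take a $k$-tuple of the rationals counted by $Y_i^{\theta_i}$, and let $q\le Y_{i+1}$ be their least common denominator. Each prime power exactly dividing $q$ divides the denominator of a random subset sum with probability at least $1/2$. There are at most $L$ such prime powers. Hence $q$ is the least common denominator of some $\ell=\lceil\log_2L\rceil+1$ subset sums, all of which lie in $k^{i+1}R_0$. There are thus at most $Y_{i+1}^{\ell\theta_{i+1}}$ possibilities for $q$ and, by \eqref{onemodulus}, at most $Y_{i+1}^{2ck}$ tuples for each. It follows that $\theta_i\le\ell\theta_{i+1}+2ck$. Therefore $\theta_0\ll L^{-\eps}(\log L)^{O(1)}$.
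\end{proof}

\section{Exponential sums}\label{sums}

For $(a,q)=1$, let $S(a/q)$ be the mean value of the periodic function
\[
V_W^{-1}\varpi(x)\,e\Bigl(\frac aq\cdot\frac{x^d-b^d}{dW}\Bigr)
\]
over the class $x\equiv b\bmod W$. In this section $\eps'>0$ is fixed and sufficiently small in terms of $d$.

\begin{lemma}\label{complete}
We have $S(0)=1+o(1)$, and $S(a/q)=0$ if $(q,W)>1$. Moreover $S(a/q)\ll q^{\eps'-1/2}$ for $q<z$, and $S(a/q)\ll q^{\eps'-1/d}$ for all $q$.
\end{lemma}

\begin{proof}
Write $x=b+Wy$, and let $p\mid W$. As $d^2\mid W$, the polynomial $(x^d-b^d)/(dW)$ is congruent to $b^{d-1}y$ modulo $p$, so it permutes the residues modulo every power of $p$. Since $\varpi(x)$ has a period in $y$ that is coprime to $p$, the mean vanishes if $p\mid q$.

Now let $(q,W)=1$. By \eqref{sieve}, replacing $\varpi$ by the indicator of the integers without prime factors below $z$ changes $S(a/q)$ by $O(1/z)$. If $q<z$, what remains is a unimodular multiple of the average of $e(a'x^d/q)$ over the reduced residues, for some $a'$ coprime to $q$. This is $O(q^{\eps'-1/2})$ by \cite[Lemma 8.5]{Hua}, and it is $1$ when $q=1$. If $q\ge z$, we expand $\varpi$ and use the bound $O(q^{1-1/d})$ for complete Gauss sums \cite[Theorem 4.2]{Vau}. This gives
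\[
S(a/q)\ll L\sum_{l\le X}\frac{(q,l)}l\,q^{-1/d}\ll q^{\eps'-1/d}.\qedhere
\]
\end{proof}

\begin{lemma}\label{expansion}
Put $\varsigma=2^{-d}/20$. Uniformly for $\alpha\in\bT$,
\[
\hat\nu(\alpha)=\sum_{q\le X^{1/10}}\ \sum_{\substack{a\bmod q\\(a,q)=1}}S(a/q)\,\widehat{1_{[1,N]}}(\alpha-a/q)+O(NX^{-\varsigma}).
\]
\end{lemma}

\begin{proof}
The fractions other than one nearest to $\alpha$ contribute $O(X^{2/5})$ to the right hand side. On the left, expand $\varpi$. There are $X^{o(1)}$ values of $l$, each confining $x$ to a class modulo $lW$.

Suppose $\alpha=a/q+\beta$, with $q\le X^{1/10}$ and $|\beta|\le X^{1/10-d}$. Split $x$ into classes modulo $lqW$, and compare each sum with an integral, at a cost of $O(X^{d-1}(1+X^d|\beta|))$. Since
\[
\frac1W\int_0^{2X}x^{d-1}e\Bigl(\beta\,\frac{x^d-b^d}{dW}\Bigr)\d x=\widehat{1_{[1,N]}}(\beta)+O(X^{1/5}),
\]
we obtain the term corresponding to $a/q$, with error $O(X^{d-4/5+o(1)})$.

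Suppose instead that there is no such approximation. The sum on the right is then $O(X^{d-1/10})$. On a class modulo $lW$, the phase is a polynomial of degree $d$ with leading coefficient $k\alpha$, for some positive integer $k=X^{o(1)}$. Dirichlet's theorem gives $q'\le X^{d-1/20}$ and $(a',q')=1$ with $|q'k\alpha-a'|\le X^{1/20-d}$, and our supposition forces $q'>X^{1/20}$. Weyl's inequality \cite[Lemma 2.4]{Vau} and partial summation now yield $\hat\nu(\alpha)\ll X^{d-2\varsigma+o(1)}$.
\end{proof}

\begin{lemma}\label{local}
Fix an integer $m\ne0$, let $L^{-30}\le\rho\le L^{-1}$, and let $\chi$ be the image of $\chi_\rho$ under multiplication by $m$. Suppose that $\beta=\xi*\chi$ is supported in $[1,N]$, where $\xi\ge0$ has mass at most $2$. Then $\widehat{\nu\beta}=\hat\beta+o(1)$ uniformly. Moreover, if $\sigma$ is a finite measure on $\bT$ and $\fm=\fm(\sigma;m\cdot B(\rho L^{-5}))$, then
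\[
\int|\widehat{\nu\beta}|^5\d\sigma\ll\fm+z^{-1/d}\sigma(\bT),\qquad\int|\widehat{\nu\beta}|^{2d+1/8}\d\sigma\ll\fm+X^{-\varsigma}\sigma(\bT).
\]
\end{lemma}

\begin{proof}
We have $\int|\hat\beta|\le\chi(0)\le X^{o(1)}/N$. Put $R=(m\cdot B(\rho L^{-5}))^\perp$. Lemma \ref{expansion} and \eqref{chi} give
\[
\widehat{\nu\beta}(\gamma)=\sum_{a/q\in\gamma+R}S(a/q)\hat\beta(\gamma-a/q)+O(X^{-\varsigma/2}),
\]
where the sum is over reduced fractions with $q\le X^{1/10}$ and $(q,W)=1$. Multiplication by $m$ is injective on these fractions, as $m\mid W$, and it sends the difference of any two of them into $B(L^{-36})^\perp$. By Lemma \ref{rationals}, at most $Y^{o(1)}$ of them have $q\le Y$, for any $Y\ge2$. Hence
\begin{equation}\label{few}
\sum_{a/q\in\gamma+R}q^{-\eps'}\ll1.
\end{equation}
Every $q>1$ that occurs exceeds $\log L$, so the first claim follows from Lemma \ref{complete}.

By \eqref{few} and H\"older's inequality, the $u$th power of the modulus of the sum has $\sigma$-integral
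\[
\ll\fm\sum_q\sum_a\bigl(q^{\eps'}|S(a/q)|\bigr)^u.
\]
For $u=2d+1/8$ this is $O(\fm)$, by Lemma \ref{complete}. For $u=5$ we first discard the terms with $q\ge z$, which by \eqref{few} contribute $O(z^{-1/(2d)})$ pointwise, and then argue in the same way.
\end{proof}

Taking $\xi$ to be a point mass, we see that
\begin{equation}\label{flat}
\nu*\chi(y)=1+o(1)\qquad(y\in\operatorname{supp}f+B(1)).
\end{equation}
Combining this with Lemma \ref{spread}, both at radius $\rho/2$, we obtain
\begin{equation}\label{upper}
f(E)\le(1+o(1))\,\delta\,|E+m\cdot B(\rho)|\qquad(L^{-20}\le\rho\le L^{-1}),
\end{equation}
for fixed $m\ne0$. This follows first for $E\subseteq\operatorname{supp}f$, and hence for all $E\subseteq\bZ$.

\section{The restriction estimate}\label{restriction}

Let $P,P',P'',P'''$ be regular balls at scales $L^{-1},L^{-4},L^{-7},L^{-13}$ respectively. Put $m=c_1c_2$ and
\[
P_1=c_2\cdot P,\quad P_2=c_1\cdot P,\quad P_3=m\cdot P',\quad P_4=mc_3\cdot P'',\quad P_5=m\cdot P''',
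\]
and let $P_i^+$ be the corresponding dilates of the enlarged balls.

By \eqref{upper}, we have $f(y+P_i)\le(1+o(1))\delta|P_i|$ for all $y$. On the other hand, let $E$ be extremal in the definition of $\delta$, and put $E'=E+B(1/2)$. Then, by \eqref{flat},
\[
\sum_{y\in E'}\frac{f(y+P_i)}{|P_i|}\ge f(E)=\delta\,\nu(E+B(1))\ge(1-o(1))\delta|E'|.
\]
We may therefore fix $y\in E'$ such that $f(y+P_i)\sim\delta|P_i|$ for $i=1,2,3$. For these $i$, let $\mu_i$ be the probability measure on $P_i$ proportional to $f(y+\cdot)$, and write $\mu=\mu_3$.

Let $\chi$ be the image of $\chi_{L^{-7}}$ under multiplication by $m$, and put
\[
\beta=|P_3|^{-1}1_{P_3^+}*\chi,\qquad\tilde\nu=\nu(y+\cdot)\,\beta,\qquad B_0=m\cdot B(L^{-12}).
\]
Since $\beta=|P_3|^{-1}$ on $P_3+m\cdot B(L^{-7})$, we have $\mu\le e^{3\Delta}\tilde\nu$. Lemma \ref{local} applies to a translate of $\tilde\nu$, with $\fm=\fm(\sigma;B_0)$. We abbreviate $\fm(\,\cdot\,;B_0)$ to $\fm(\cdot)$.

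Let $|\Lambda|\le L/2$ and $L^7\le M\le\exp(O(\log^2L))$. Let $Q$ be a $\frac16$-regular ball for the gauge with unit ball $B[m,\Lambda,M]$. Applying Lemma \ref{spread} to the sets $y+(P_3\cap(n-Q))$, with $6L^2M$ in place of $M$, we find that
\begin{equation}\label{dominate}
\mu*u_Q\le e^{2\eta|\Lambda|+o(1)}\,\tilde\nu*u_{Q^+}.
\end{equation}

\begin{lemma}[Fourier decay]\label{decay}
Uniformly for $\gamma\in\bT$ and $h\in m\cdot B(L^{-6})$, we have $|\hat\mu(\gamma)|\,|1-e(\gamma h)|=o(1)$.
\end{lemma}

\begin{proof}
Take $\Lambda=\{\gamma\}$ and $M=L^7$ in \eqref{dominate}. Both sides have mass $1+o(1)$, so they differ by $o(1)$ in $\ell^1$. As $\hat u_Q(\gamma)$ and $\hat u_{Q^+}(\gamma)$ are $1+o(1)$, Lemma \ref{local} gives $\hat\mu(\gamma)=\hat\beta(\gamma)+o(1)=\hat u_{P_3}(\gamma)+o(1)$. Now apply \eqref{period}.
\end{proof}

The next lemma removes, in $j$ stages, the loss $e^{O(\Delta)}$ incurred by majorising $\mu$. Put $\Delta_i=\Delta U^{-i}$, so that $\Delta_j=1$.

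\begin{lemma}\label{chain}
Let $0\le i\le j$, and fix $C\ge1$. For every completely positive $g$,
\[
\langle g,\mu^{\circ(3i+3)}\rangle\le e^{O_C(\Delta_i)}\fm(g)+e^{-CU\Delta_i}g(0).
\]
\end{lemma}

\begin{proof}
Normalise so that $g(0)=1$. The case $i=0$ follows from $\mu\le e^{3\Delta}\tilde\nu$ and Lemma \ref{local}, since $\tilde\nu$ has mass $O(1)$ and $U\Delta=o(\log z)$.

Let $i\ge1$. Put $g_1=g*\mu^{\circ3}$, so that $g_1(0)\le1$, and let $\theta=\langle g_1,\mu^{\circ3i}\rangle$ be the quantity to be bounded. We may assume that $\theta\ge e^{-CU\Delta_i}$. Let $p=\lceil U\rceil$. Jensen's inequality and the inductive hypothesis, with $4C$ in place of $C$, give
\[
\theta^p\le\langle g_1^p,\mu^{\circ3i}\rangle\le e^{O(\Delta_{i-1})}\fm(g_1^p)+e^{-4CU\Delta_{i-1}}.
\]
The last term is at most $\theta^p/2$, so $\fm(g_1^p)^{1/p}\ge\theta e^{-O(\Delta_i)}$.

Apply Lemma \ref{increment} with $E=\Delta_i$ to the gauge with unit ball $B_0$. We obtain $\Lambda$ and $M$, with $\eta|\Lambda|\le\Delta_i$ and $L^{12}\le M\le\exp(O(\log^2L))$, such that
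\[
\theta e^{-O(\Delta_i)}\le\fm(g_1;B[m,\Lambda,M]).
\]
By \eqref{compare}, \eqref{dominate} and Lemma \ref{local}, the right hand side is at most
\[
2\langle g,(\mu*u_Q)^{\circ3}\rangle\ll e^{12\Delta_i}\int|\hat{\tilde\nu}|^6\d\sigma_g\ll e^{12\Delta_i}\bigl(\fm(g)+z^{-1/d}\bigr).
\]
This completes the induction.
\end{proof}

\begin{lemma}\label{moment}
For $i\in\{1,2\}$ and $3\le l\le s$,
\[
\int_\bT|\hat\mu_i(c_i\alpha)|^2\,|\hat\mu(c_l\alpha)|^{s-5/2}\d\alpha\ll|P|^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be the image of $\mu_i$ under multiplication by $c_i$, and put $g_0(h)=\phi^\circ(c_lh)$. Splitting $\phi$ into classes modulo $c_l$ shows that $g_0$ is completely positive. The measure $\sigma_0=\sigma_{g_0}$ is the image of $|\hat\mu_i(c_i\alpha)|^2\d\alpha$ under multiplication by $c_l$, so our integral is $\int|\hat\mu|^{s-5/2}\d\sigma_0$.

Put $\omega=u_{P_5}^\circ$. Then $\langle g_0,\omega\rangle$ is the collision probability of $c_in+c_lh$, where $n$ and $h$ are drawn independently from $\mu_i$ and $u_{P_5}$. It is therefore at most $\max_x\mu_i(E_x)/|P_5|$, where $E_x=\{n:x-c_in\in c_l\cdot P_5\}$. As $|E_x+c_lm\cdot B(L^{-16})|\le|P_5^+|$, we deduce from \eqref{compare} and \eqref{upper} that
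\begin{equation}\label{gzero}
\fm(g_0)\le2\langle g_0,\omega\rangle\ll|P|^{-1}.
\end{equation}

\emph{Small values.} Each of $\mu_1,\mu_2,\mu_3$ is bounded by $X^{-1+o(1)}$. Our hypothesis on \eqref{hyp} thus bounds the $2t$th moments of their Fourier transforms by $X^{-d+o(1)}$. Since $s-5/2\ge(2t-2)+1/2$, H\"older's inequality shows that the set where $|\hat\mu|\le2X^{-\varsigma/(5d)}$ contributes $O(X^{-d})$, which is acceptable.

For $X^{-\varsigma/(5d)}\le\tau\le1/2$, put $\cM=\sigma_0\{|\hat\mu|\ge\tau\}$. By dyadic summation, it suffices to prove that
\begin{equation}\label{level}
\cM\ll\tau^{21/8-s}|P|^{-1}.
\end{equation}
Suppose $\cM>0$, and let $\sigma$ be the restriction of $\sigma_0/\cM$ to $\{|\hat\mu|\ge\tau\}$. This is a symmetric probability measure. We begin as in Bourgain's treatment of large values \cite{Bou}. The function
\[
F_1(n)=\int\frac{\overline{\hat\mu(\gamma)}}{|\hat\mu(\gamma)|}\,e(\gamma n)\d\sigma(\gamma)
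\]
satisfies $\langle\mu,F_1\rangle\ge\tau$. Hence, for any $k\in\bN$,
\begin{equation}\label{tomas}
\tau^{2k}\le\langle\mu,|F_1|^{2k}\rangle\le e^{3\Delta}\langle\tilde\nu,|F_1|^{2k}\rangle\le e^{3\Delta}\int|\hat{\tilde\nu}|\d\sigma^{*2k}.
\end{equation}

\emph{Intermediate values.} Take $k=1$, raise \eqref{tomas} to the power $2d+1/8$, and apply Lemma \ref{local}. The term $X^{-\varsigma}$ is negligible, and $\fm(\sigma^{*2})\le\fm(g_0)/\cM$. Therefore $\cM\ll e^{O(\Delta)}\tau^{-4d-1/4}|P|^{-1}$. As $s\ge4d+3$, this proves \eqref{level} for $\tau\le e^{-C_1\Delta}$, where $C_1$ is a suitable constant.

\emph{Large values.} Let $\tau>e^{-C_1\Delta}$. Put $F(n)=\int e(\gamma n)\d\sigma(\gamma)\in[-1,1]$ and $k=\lceil C_2\Delta/\log(1/\tau)\rceil$, with $C_2$ a large constant. Raising \eqref{tomas} to the fifth power, and using Lemma \ref{local} and \eqref{compare}, we obtain
\[
\langle F^{2k},\omega\rangle\ge e^{-16\Delta}\tau^{10k}-O(z^{-1/d})\ge2\tau^{41k/4}.
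\]
For one choice of sign, the set where $\pm F\ge\tau^{41/8}$ thus has $\omega$-mass at least $\tau^{41k/4}/2\ge e^{-O(\Delta)}$. Let $\xi$ be $\omega$ conditioned on this set. By the Cauchy--Schwarz inequality,
\begin{equation}\label{xi}
\int|\hat\xi|^2\d\sigma\ge\langle F,\xi\rangle^2\ge\tau^{41/4}.
\end{equation}

Define $G_0=g_0*\xi^\circ$ and $G_a=G_{a-1}*\mu^{\circ(3a+3)}$ for $1\le a\le j$. These functions are completely positive, with $\fm(G_a)\le\fm(g_0)$. As $0\le\hat\omega\le1$, it follows from \eqref{gzero} that
\[
G_0(0)\le e^{O(\Delta)}\langle g_0,\omega^\circ\rangle\le e^{O(\Delta)}|P|^{-1}.
\]
Since $U\Delta_a=\Delta_{a-1}$, Lemma \ref{chain} now gives $G_a(0)\le e^{O(\Delta_a)}|P|^{-1}$ for $a=1,\ldots,j$ in turn. In particular $G_j(0)\ll|P|^{-1}$. On the other hand, by \eqref{xi},
\[
G_j(0)=\int|\hat\xi|^2|\hat\mu|^{3j(j+3)}\d\sigma_0\ge\cM\,\tau^{3j(j+3)+41/4}.
\]
As $s\ge3r(r-1)+7=3j(j+3)+13$, this proves \eqref{level}.
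\end{proof}

\section{The density bound}\label{density}

Draw $n_1$ from $\mu_1$, $n_2$ from $\mu_2$, and $n_3,\ldots,n_s$ from $\mu$, all independently. Let $\mathcal T$ be the probability that $\mathbf c\cdot\mathbf n=0$. Let $\mathcal T'$ be the same probability after $n_1$ and $n_2$ are replaced by $n_1+h_1$ and $n_2+h_2$, where $h_1,h_2$ are independent and uniform on $P_4$.

By \eqref{upper}, we have $\mu_i*u_{P_4}\le(1+o(1))/|P|$ for $i=1,2$. Consequently the laws of
\[
c_1(n_1+h_1)\qquad\text{and}\qquad-c_2(n_2+h_2)-c_3n_3-\cdots-c_sn_s
\]
are both bounded by some $a=(1+o(1))/|P|$. Both are supported on $m\cdot P^+$. Subtracting each law from $a$, multiplying, and summing over this set, we obtain
\[
\mathcal T'\ge2a-a^2|P^+|=(1-o(1))/|P|.
\]

Next, $c_1h_1+c_2h_2$ lies in $c_3m\cdot B(L^{-6})$. Lemma \ref{decay} therefore gives
\[
|\hat\mu(c_3\alpha)|^{1/2}\,|1-\hat u_{P_4}(c_1\alpha)\hat u_{P_4}(c_2\alpha)|=o(1),
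\]
uniformly in $\alpha$. By orthogonality and Lemma \ref{moment},
\[
|\mathcal T-\mathcal T'|\le o(1)\sum_{i=1}^2\sum_{l=3}^s\int_\bT|\hat\mu_i(c_i\alpha)|^2|\hat\mu(c_l\alpha)|^{s-5/2}\d\alpha=o(|P|^{-1}).
\]
Hence $\mathcal T\gg|P|^{-1}\gg X^{-d}$.

Each tuple $\mathbf n$ has probability at most $X^{-s+o(1)}$. The relations $x_i^d=b^d+dW(y+n_i)$ define elements $x_i$ of $A$ and, as the $c_i$ sum to zero, they turn $\mathbf c\cdot\mathbf n=0$ into \eqref{actual}. We have thus found at least $X^{s-d-o(1)}$ solutions to \eqref{actual} in $A^s$. However, under our hypotheses on $t$ and $s$, the number of trivial solutions in $[X]^s$ is at most $X^{s-d-d/(s-1)+o(1)}$, by \cite[Lemma 6.1]{Cho}. This contradiction completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{BK} M. Bateman and N. H. Katz, \emph{New bounds on cap sets}, J. Amer. Math. Soc. \textbf{25} (2012).
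\bibitem{Beh} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946).
\bibitem{BM} T. F. Bloom and J. Maynard, \emph{A new upper bound for sets with no square differences}, Compos. Math. \textbf{158} (2022).
\bibitem{BS} T. F. Bloom and O. Sisask, \emph{An improvement to the Kelley--Meka bounds on three-term arithmetic progressions}, arXiv:2309.02353.
\bibitem{Bou} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. \textbf{67} (1989).
\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016).
\bibitem{BP} T. D. Browning and S. Prendiville, \emph{A transference approach to a Roth-type theorem in the squares}, Int. Math. Res. Not. IMRN (2017), 2219--2248.
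\bibitem{Cho} S. Chow, \emph{Roth--Waring--Goldbach}, Int. Math. Res. Not. IMRN (2018), 2341--2374.
\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010).
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. (2) \textbf{201} (2025).
\bibitem{Gre} B. Green, \emph{Roth's theorem in the primes}, Ann. of Math. (2) \textbf{161} (2005).
\bibitem{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, preprint (2024).
\bibitem{Hua} L. K. Hua, \emph{Additive theory of prime numbers}, Amer. Math. Soc., 1965.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. FOCS 2023, 933--973.
\bibitem{PTZZ} Z. Pei, M. Tan, W. Zhang and L. Zhao, \emph{Translation invariant quadratic forms in 8 variables and dense sets of primes}, arXiv:2610.01091.
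\bibitem{Rag1} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, preprint (2025).
\bibitem{Rag2} R. Raghavan, \emph{Improved bounds for 3-progressions}, arXiv:2603.27045.
\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA 2012.
\bibitem{Rot} K. F. Roth, \emph{On certain sets of integers}, J. London Math. Soc. \textbf{28} (1953), 104--109.
\bibitem{SS} T. Schoen and O. Sisask, \emph{Roth's theorem for four variables and additive structures in sums of sparse sets}, Forum Math. Sigma \textbf{4} (2016).
\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge Univ. Press, 1997.
\end{thebibliography}
\end{document}
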